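\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\HB}{H^2_{\mathrm{BMO}}}

\begin{document}
\title{Systems of BSDEs with BMO Coefficients or Quadratic Drivers:\\ Irreducible Coupling Rules Out Well-Posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
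\maketitle

\begin{abstract}
We ask how much coupling through $Z$ a well-posed system of backward stochastic differential equations (BSDEs) can have, on a finite or infinite horizon. For linear systems whose BMO coefficient ranges over a given space of matrices, existence and uniqueness are each equivalent to simultaneous triangularizability. The main result concerns a driver that is a fixed quadratic form in $Z$. If there are at least two equations and no proper subsystem decouples in any linear coordinates, then the system is not well posed: some bounded terminal value has either no solution or more than one. If solutions obey an a priori bound, uniqueness fails, the initial values of the solutions fill a ball, and no Lipschitz perturbation of the driver restores uniqueness. It follows that an $n$-player price impact game, and the incomplete-market Radner model with exponential utilities, have a continuum of equilibria for suitable bounded data.
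\end{abstract}

{\bf AMS Subject Classification:} 60H10, 60G44, 91A15, 91B50

{\bf Keywords:} system of BSDEs, BMO coefficient, quadratic driver, infinite horizon, non-uniqueness, Nash equilibrium, Radner equilibrium

\section{Introduction}

Let $W$ be a $d$-dimensional Brownian motion with augmented filtration $(\F_t)$, and let $T\in(0,\infty]$. We consider two systems of $n$ BSDEs. The first is linear:
\begin{equation}\label{lin}
Y_t=\xi+\int_t^T\sum_{k=1}^d A_{k,s}Z_{k,s}\,ds-\int_t^T Z_s\,dW_s .
\end{equation}
Here $Z_k$ is the $k$-th column of $Z$, and $A_1,\dots,A_d$ are BMO processes of $n\times n$ matrices. The second is quadratic:
\begin{equation}\label{quad}
Y_t=\xi+\int_t^T\big(f(Z_s)+g(s,Y_s,Z_s)\big)\,ds-\int_t^T Z_s\,dW_s ,
\end{equation}
where $f$ is a homogeneous quadratic polynomial and $g$ is Lipschitz. A system is \emph{well posed} if every bounded $\xi$ admits exactly one solution with $Y$ bounded and $Z$ in BMO.

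Our starting point is the work of Cheng, Fu and Xia \cite{CFX}. They reduce an infinite-horizon liquidation problem with regime switching to a Riccati system and to linear systems with BMO coefficients, and they solve the latter by comparison. In their systems the equations communicate only through $Y$, and the $i$-th equation contains only the $i$-th row of $Z$. This diagonal structure is typically lost when several agents act on the same price, and one needs to know what can replace it. For quadratic drivers the question goes back to Peng's list of open problems \cite{Peng}. The global well-posedness theorems for arbitrary bounded data that we know of all assume that the quadratic part of the driver decouples in some way. We prove that for \eqref{lin} and \eqref{quad} such an assumption is unavoidable.

The first contribution settles the linear case (Theorem \ref{thm:lin}). Let $A$ range over all BMO processes with values in a linear space $\mathcal A$. Then existence for all data, uniqueness for all data, and triangularizability of $\mathcal A$ are equivalent.

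The second and main contribution concerns one fixed nonlinear driver (Theorem \ref{thm:main}). Call $f$ irreducible if no proper nonzero family of linear combinations of the equations forms a closed system. We show that \emph{no irreducible system with $n\ge2$ and $g=0$ is well posed}. If solutions satisfy an a priori bound, as they do in the usual applications, it is uniqueness that fails, and it fails for every Lipschitz $g$. The linear result does not imply this. The coefficient of the linearized equation is now generated by a solution, which has to stay bounded, and that constraint can suppress the instability.

The proof measures the largest amplification of a terminal perturbation over all solutions that end in a fixed ball. If it is infinite, we construct a continuum of solutions. If it is finite, translation invariance yields a maximum principle in a norm with an exponential weight. Irreducibility then produces a complete geodesic of the connection defined by $f$ whose two ends go to infinity at a bounded distance from each other. Such a geodesic violates the a priori bound.

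Two lines of earlier work are relevant. The first concerns linear systems. Delbaen and Tang \cite{DT} and Harter and Richou \cite{HR} treat coefficients that are small or sliceable in BMO. Jackson and \v Zitkovi\'c \cite{JZ} prove well-posedness for triangular coefficients, and Jackson \cite{J} does so for certain outer products. Particular two-dimensional counterexamples appear in \cite{Em,J,JZ}. The new part of Theorem \ref{thm:lin} is that counterexamples exist in every non-triangular space.

The second line concerns quadratic systems. The scalar theory is due to Kobylanski \cite{Ko}. Systems are solvable for small data \cite{Te}, for diagonal, triangular and related drivers \cite{FHT,HT,J,JZ,Luo}, and for H\"older Markovian data under structure conditions \cite{XZ}. Frei and dos Reis \cite{FdR} give an example of non-existence. The closest result is that of Wang \cite{Wang}, for a two-parameter family of two-player games with $n=2$ and $d=1$. Wang proves existence for all bounded data, and shows by a bifurcation argument that uniqueness fails exactly off a critical curve. Theorem \ref{thm:main} holds for all $n\ge2$, all $d$ and every irreducible $f$, and it identifies that curve as the set of reducible drivers in the family. It also shows that the Radner equilibrium of \cite{KXZ}, which is unique for small or regular Markovian endowments \cite{KXZ,XZ}, is not unique in general.

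Several tools are borrowed. Repeating an amplifying block until a geometric time, as we do, is also a feature of \cite{Wang}. The invariant norm is modelled on extremal norms for matrix products \cite{Ba}. The passage to an exponential weight follows the classical argument for positive harmonic functions on groups \cite{Ma}. The link between quadratic systems and geodesics is due to Darling \cite{Da}.

Section \ref{sec:structure} defines the coupling structures and presents two model systems. Section \ref{sec:lin} treats \eqref{lin} and Section \ref{sec:quad} treats \eqref{quad}. Section \ref{sec:app} draws the consequences for regime switching and for equilibria.

\subsection{Notation, conventions, assumption and solution space}

\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm, $\mathsf e_1,\dots,\mathsf e_n$ for the standard basis of $\R^n$, and $\B$ for its open unit ball. For $w\in\R^n$ and $e\in\R^d$, let $w\otimes e=we^\top\in\R^{n\times d}$. For a subspace $E\subset\R^n$, let $E^d$ be the set of matrices in $\R^{n\times d}$ with columns in $E$. Conditional expectation given $\F_\tau$ is $\E_\tau$.

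On a given time interval, $S^\infty$ is the space of bounded continuous adapted processes. The spaces $\HB$ and $M^\infty$ consist of the progressively measurable processes for which, respectively,
\[
\|Z\|^2_{\BMO}=\sup_\tau\Big\|\E_\tau\int_\tau|Z_s|^2ds\Big\|_\infty<\infty,\qquad
\|\beta\|_{M^\infty}=\sup_\tau\Big\|\E_\tau\int_\tau|\beta_s|\,ds\Big\|_\infty<\infty .
\]
Here $\tau$ runs over stopping times, and the integrals extend to the end of the interval.

\textbf{Conventions.}
\begin{enumerate}
\item The constant $c$ may change between occurrences.
\item For \eqref{lin}, and for \eqref{quad} with $g=0$, the horizon is immaterial. Indeed, let $h$ be a smooth bijection between two time intervals with $h'>0$. Changing time by $h$, and multiplying $Z$ and $A$ by $\sqrt{h'}$, preserves both equations and the BMO norms.
\end{enumerate}

\begin{ass}\label{ass}
The map $f:\R^{n\times d}\to\R^n$ is a homogeneous quadratic polynomial. The random field $g$ is progressively measurable and, for some constant $\kappa$, it is $\kappa$-Lipschitz in $(y,z)$ with $|g(t,0,0)|\le\kappa$. If $T=\infty$, then $g=0$.
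\end{ass}

\textbf{The solution space.} Unless stated otherwise, $\xi\in L^\infty(\F_T;\R^n)$, and a \emph{solution} is a pair $(Y,Z)\in S^\infty\times\HB$ satisfying the equation.

\section{Coupling structures and model systems}\label{sec:structure}

\begin{definition}
Let $\mathcal A$ be a linear subspace of $(\R^{n\times n})^d$. A subspace $E\subset\R^n$ is \emph{invariant} if $A_kE\subset E$ for all $A\in\mathcal A$ and all $k$. The space $\mathcal A$ is \emph{irreducible} if only $\{0\}$ and $\R^n$ are invariant. It is \emph{triangular} if there is a chain of invariant subspaces of dimensions $0,1,\dots,n$.
\end{definition}

For the driver $f$, write $Df(z)z'=\sum_kA_k(z)z'_k$. The matrices $A_k(z)$ are linear in $z$. For $e\in\R^d$ put $A_e(z)=\sum_ke_kA_k(z)$, so that $A_e(z)w=Df(z)(w\otimes e)$. Since $f$ is quadratic,
\begin{equation}\label{sym}
f(z+z')=f(z)+Df(z)z'+f(z'),\qquad Df(z)z=2f(z),\qquad A_e(h\otimes e')w=A_{e'}(w\otimes e)h .
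\end{equation}
We call $f$ irreducible, or triangular, if $\mathcal A_f=\{A(z):z\in\R^{n\times d}\}$ is. By \eqref{sym}, $E$ is invariant exactly when $f(z)$ modulo $E$ depends only on $z$ modulo $E^d$. For $g=0$, this says that $Y$ modulo $E$ solves a closed system.

\begin{definition}
The driver $f$ satisfies the \emph{a priori bound} if, for each $M$, the initial values $Y_0$ of all solutions of \eqref{quad} with $g=0$ and $\|\xi\|_\infty\le M$ form a bounded set.
\end{definition}

Two systems will serve as models.

$\bullet$ The game with quadratic costs \cite{BF,XZ} has $d=1$ and
\begin{equation}\label{game}
f^i(z)=z^i\sum_{j=1}^nz^j-\frac12(z^i)^2 .
\end{equation}

$\bullet$ The Radner system \cite{KXZ} has $d=2$. Write $\mu,\nu\in\R^n$ for the columns of $z$, and fix weights $\alpha_i>0$ that sum to one. Then
\begin{equation}\label{radner}
f^i(z)=\frac12\lambda^2-\lambda\mu^i-\frac12(\nu^i)^2,\qquad\lambda=\alpha\cdot\mu .
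\end{equation}

\begin{lemma}\label{lem:models}
For $n\ge2$, the drivers \eqref{game} and \eqref{radner} are irreducible and satisfy the a priori bound.
\end{lemma}

The proof is in Appendix \ref{app}.

\section{Linear systems with BMO coefficients}\label{sec:lin}

\subsection{A preliminary lemma}

We use the following result from \cite[Sections 2.1 and 2.2]{JZ}. It includes the case $A=0$.

\begin{lemma}\label{lem:JZ}
Let $A\in\HB$ take values in a triangular space, and let $\beta\in M^\infty$. Then \eqref{lin}, with $\beta$ added to the driver, has a unique solution, and
\[
\|Y\|_\infty+\|Z\|_{\BMO}\le c\big(\|\xi\|_\infty+\|\beta\|_{M^\infty}\big).
\]
The constant depends only on $n$, $d$, $\|A\|_{\BMO}$ and the triangularizing basis.
\end{lemma}

\subsection{Triangularity is necessary}

\begin{theorem}\label{thm:lin}
For a linear subspace $\mathcal A\subset(\R^{n\times n})^d$, the following are equivalent.
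\begin{enumerate}
\item[(i)] $\mathcal A$ is triangular.
\item[(ii)] For every $\mathcal A$-valued $A\in\HB$ and every $\xi$, the system \eqref{lin} has at most one solution.
\item[(iii)] For every $\mathcal A$-valued $A\in\HB$ and every $\xi$, the system \eqref{lin} has at least one solution.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:JZ}, (i) implies (ii) and (iii). Suppose that (i) fails, and take $T=\infty$. In a maximal chain of invariant subspaces, let $E'\subset E$ be the first consecutive pair with $n':=\dim E/E'\ge2$. Then $\mathcal A$ is triangular on $E'$ and irreducible on $E/E'$. Identify $E/E'$ with $\R^{n'}$, write $\bar A$ for the induced matrices, and fix a linear section $\iota:E/E'\to E$.

{\bf Step 1:} {\it amplification on the quotient.}
Let $A^1,\dots,A^m$ be a basis of $\mathcal A$. Let $A_t$ be the $m$-periodic coefficient equal to $A^i$ on $[i-1,i)$, and solve $dS=S\sum_k\bar A_{k,t}\,dW^k$ with $S_0=I$. By It\^o's formula, the quotient system on $[0,t]$ with terminal value $\zeta$ has initial value $\E[S_t\zeta]$.

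For $v\ne0$ we have $\E|S_m^\top v|\ge|v|$. Equality would force $S_m^\top v\in\R v$, so the martingale $S^\top_tv$ would stay in $\R v$. As it never vanishes, $v$ would be an eigenvector of every $(\bar A^i_k)^\top$, and $v^\perp$ would be invariant. This is excluded. By compactness, $\E|S_m^\top v|\ge\rho|v|$ for all $v$, with $\rho>1$. By independence there is a multiple $L$ of $m$ with $\E|S_L^\top v|\ge4n'|v|$ for all $v$.

The compact convex set $\{\E[S_L\zeta]:|\zeta|\le1\}$ therefore contains the ball of radius $4n'$. Choosing one $\zeta$ for each basis vector, we obtain an $\F_L$-measurable matrix $\Gamma$ with
\[
\E[S_L\Gamma]=4I\qquad\text{and}\qquad|\Gamma p|\le|p|\quad\text{for all }p .
\]

{\bf Step 2:} {\it failure of uniqueness.}
Divide time into blocks of length $L+1$. During the first unit of each block set $A=0$, and at its end observe the sign of the increment of $W^1$. If the sign is positive, use the coefficient of Step 1 for the rest of the block. If it is negative, set $A=0$ forever. This $A$ is bounded and vanishes after a geometric number of blocks, so $A\in\HB$.

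Let $G_k$ be the event that the first $k$ signs are positive, and let $\Gamma_k$ be the copy of $\Gamma$ in block $k$. If $p$ is known at the start of block $k$, the terminal value $\one_{G_k}\Gamma_kp$ gives the value $2\cdot\one_{G_{k-1}}p$ at that start. Take $p_0\ne0$ and put $p_k=\frac12\one_{G_k}\Gamma_kp_{k-1}$. The solutions on the blocks with terminal values $p_k$ then fit together. They are uniformly bounded in $S^\infty\times\HB$ and vanish after the first negative sign. This gives a nonzero solution $(\bar Y,\bar Z)$ of the quotient system with terminal value $0$.

The pair $(\iota\bar Y,\iota\bar Z)$ solves \eqref{lin} with an additional $E'$-valued term $\beta\in M^\infty$ in the driver. Subtract the $E'$-valued solution with the same $\beta$ and terminal value $0$, which Lemma \ref{lem:JZ} provides. The result is a nonzero solution of \eqref{lin} with $\xi=0$.

{\bf Step 3:} {\it failure of existence.}
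Let $(\Omega_k)_{k\ge1}\subset\F_1$ be a partition into sets of positive probability. Start the blocks at time $1$. On $\Omega_k$, use only the first $k$ blocks and put $\xi=\iota(\one_{G_k}\Gamma_k\cdots\Gamma_1p_0)$. Then $A\in\HB$ and $\xi$ is bounded. On $\Omega_k$ the coefficient is bounded and vanishes after a deterministic time. Hence the solution on $[1,\infty)$ is unique there, takes values in $E$, and satisfies $Y_1=2^kp_0$ modulo $E'$. So no bounded solution exists.
\end{proof}

If $Y$ is not required to be bounded, this also settles uniqueness for quadratic drivers.

\begin{corollary}\label{cor:bmo}
Let $g=0$. The system \eqref{quad} has at most one solution with $Z\in\HB$ for every $\xi\in L^2$ if and only if $f$ is triangular.
\end{corollary}

\begin{proof}
The difference of two such solutions is bounded, because $f(Z)-f(Z')\in M^\infty$. By \eqref{sym} it solves \eqref{lin} with coefficient $A((Z+Z')/2)$ and terminal value $0$. So it vanishes if $f$ is triangular.

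Otherwise, Theorem \ref{thm:lin} gives $\bar Z\in\HB$ and a nonzero solution $(U,V)$ of \eqref{lin} with coefficient $A(\bar Z)$ and terminal value $0$. Define
\[
Y^\pm_t=\pm U_0-\int_0^tf(\bar Z\pm V)\,ds+\int_0^t(\bar Z\pm V)\,dW .
\]
By \eqref{sym}, $Y^+-Y^-=2U$. These are two distinct solutions with the same terminal value.
\end{proof}

\section{Quadratic systems with bounded terminal values}\label{sec:quad}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $f$ be irreducible. Then at least one of the following holds.
\begin{enumerate}
\item[(I)] There is $\varepsilon_0>0$ with the following property. For all $T$ and $g$ as in Assumption \ref{ass} there is a bounded $\xi$ such that, for every $u\in\R^n$ with $|u|\le\varepsilon_0$, the system \eqref{quad} has a solution with $Y_0=u$.
\item[(II)] For $g=0$ there are solutions $(Y^m,Z^m)$ whose terminal values are uniformly bounded, each taking at most two values, while $|Y^m_0|\to\infty$.
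\end{enumerate}
In particular, (I) holds if $f$ satisfies the a priori bound. In all cases, \eqref{quad} with $g=0$ is not well posed.
\end{theorem}

\begin{remark}
Alternative (II) cannot be omitted. Take $d=1$, identify $\R^2$ with $\mathbb C$, and let $f(z)=z^2/2$, which is irreducible. For every solution with $g=0$, the process $e^Y$ is a bounded martingale. Two solutions with the same $\xi$ thus differ by a continuous process with values in $2\pi i\mathbb Z$ that vanishes at $T$. Hence they coincide, and (I) fails.
\end{remark}

\subsection{Preliminary lemmas}

The first lemma is the small-data theory of \cite{Te}, in a form that records smooth dependence. On an interval $[s,t]$, consider
\begin{equation}\label{local}
Y=\xi+\int_\cdot^t\big(f(Z)+\beta\big)\,dr-\int_\cdot^tZ\,dW,\qquad(\xi,\beta)\in L^\infty(\F_t)\times M^\infty .
\end{equation}

\begin{lemma}\label{lem:local}
There are $r,r_0,c>0$, depending only on $f$, with the following properties. Suppose that $\xi$ is at distance less than $2r$ from $L^\infty(\F_s)$ and that $\|\beta\|_{M^\infty}<2r$.
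\begin{enumerate}
\item[(i)] There is a unique solution of \eqref{local} with $\|Z\|_{\BMO}\le r_0$, called the local solution. Adding an element of $L^\infty(\F_s)$ to $\xi$ adds it to $Y$ and leaves $Z$ unchanged.
\item[(ii)] The local solution is a smooth function of $(\xi,\beta)$ with values in $S^\infty\times\HB$. Its derivatives of orders one to three are bounded by $c$.
\item[(iii)] Its derivative in a direction $(\zeta,0)$ is the unique solution of the linear system with coefficient $A(Z)$ and terminal value $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal Z(\xi,\beta)$ be the $Z$-component of the solution in Lemma \ref{lem:JZ} for $A=0$. This map is linear and bounded, and it vanishes on $L^\infty(\F_s)\times\{0\}$. Equation \eqref{local} is equivalent to $Z=\mathcal Z(\xi,\beta)+\mathcal Z(0,f(Z))$, with $Y=\E_\cdot[\xi+\int_\cdot^t(f(Z)+\beta)\,dr]$. Moreover,
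\[
\|f(Z)-f(Z')\|_{M^\infty}\le c\big(\|Z\|_{\BMO}+\|Z'\|_{\BMO}\big)\|Z-Z'\|_{\BMO}.
\]
Choose $r_0$ small and then $r$ small. The fixed point map is then a $\frac12$-contraction of the ball of radius $r_0$, and it is polynomial in $(Z,\xi,\beta)$. The implicit function theorem gives (i) and (ii). Differentiating the fixed point equation gives (iii), where uniqueness holds by the same contraction estimate.
\end{proof}

On $[0,1]$ with $\beta=0$, let $\Phi(\xi)=Y_0$ be the initial value of the local solution. Since $Z=\mathcal Z(\xi,0)+O(\|\xi\|_\infty^2)$,
\[
\Phi(\xi)=\E\xi+\E\int_0^1f(\mathcal Z(\xi,0))\,dt+O(\|\xi\|_\infty^3),\qquad D\Phi(\xi)u=u\quad\text{for constant }u .
\]
Let $\chi=\int_0^1Z^\chi dW$ be a centered $\R^d$-valued random variable with finitely many values. Define the quadratic map $f^\chi(z)=\E\int_0^1f(zZ^\chi_t)\,dt$. For $z,z'\in\R^{n\times d}$, Taylor's formula gives, as $\varepsilon\to0$,
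\begin{equation}\label{exp}
\begin{gathered}
\Phi(\varepsilon z\chi)=\varepsilon^2f^\chi(z)+O(\varepsilon^3),\qquad
D\Phi(\varepsilon z\chi)(z'\chi)=\varepsilon Df^\chi(z)z'+O(\varepsilon^2),\\
D\Phi(\varepsilon z\chi)\zeta=\E\zeta+O(\varepsilon\|\zeta\|_\infty).
\end{gathered}
\end{equation}
We always let $\varepsilon\to0$ first, and then $\chi\to W_1$ in $L^2$. In the second limit $f^\chi\to f$ and $\E[\chi\chi^\top]\to I$.

A \emph{branching} consists of a finite partition $(\Omega_j)\subset\F_1$ into sets of positive probability and of vectors $y_j\in\R^n$, its \emph{children}, such that $\xi=\sum_jy_j\one_{\Omega_j}$ is at distance less than $r$ from a constant. Its \emph{root} is $y=\Phi(\xi)$. Its \emph{matrices} $S_j$ are defined by $S_jw=D\Phi(\xi)(w\one_{\Omega_j})$. Translating all children translates the root and leaves the $S_j$ unchanged. If all children are equal, then $S_j=\mathbb P(\Omega_j)I$.

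\begin{lemma}\label{lem:inv}
Let $f$ be irreducible. If a subspace $D\subset\R^n$ satisfies $S_j^\top D\subset D$ for all matrices of all branchings, then $D=\{0\}$ or $D=\R^n$.
\end{lemma}

\begin{proof}
The subspace $E=D^\perp$ is invariant under all $S_j$. Use the partition generated by $\chi$. For $w\in E$ and $e\in\R^d$ we get $D\Phi(\varepsilon z\chi)((w\otimes e)\chi)\in E$. Divide by $\varepsilon$ and pass to the limit in \eqref{exp}. This gives $A_e(z)w\in E$, so $E$ is invariant.
\end{proof}

\subsection{The amplification function}

\emph{Trees} are defined recursively. A point $y$ is a tree with root $y$, and it is its own leaf. A branching with root $y$, together with a tree rooted at each child, is a tree with root $y$. All trees are finite. A leaf $\ell$ has a position $y_\ell$ and a matrix $S_\ell$, which is the product of the matrices along the path from the root to $\ell$, in that order. Define
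\[
N(y,v)=\sup\Big\{\sum_{\ell:\,y_\ell\in\B}|S_\ell^\top v|\ :\ \text{trees with root }y\Big\}\in[0,\infty].
\]
This function is subadditive and absolutely homogeneous in $v$. Call $F:\R^n\times\R^n\to[0,\infty]$ \emph{excessive} if
\[
F(y,v)\ge\sum_jF(y_j,S_j^\top v)\qquad\text{for every }v\text{ and every branching with root }y .
\]
Translates in $y$ of excessive functions are excessive. Joining trees shows that $N$ is excessive. By induction on the tree, $N$ is the smallest excessive function that dominates $|v|\one_\B(y)$.

\begin{lemma}\label{lem:harnack}
There is $\rho>0$ such that, with $c_0(a)=4^{-1-(1+|a|)/\rho}$,
\begin{equation}\label{harnack}
N(y+a,v)\ge c_0(a)N(y,v)\qquad\text{for all }a,y,v .
\end{equation}
If $f$ is irreducible, then either $N$ is finite everywhere, or $N(y,v)=\infty$ for all $y$ and all $v\ne0$.
\end{lemma}

\begin{proof}
Take two sets of probability $\frac12$, with children $y'$ and $y'+2h$. The root is $y'+h+O(|h|^2)$, and $S_1=\frac12I+O(|h|)$, uniformly in $y'$. By the inverse function theorem there is $\rho>0$ such that, whenever $|y-y'|\le\rho$, some branching has root $y$, first child $y'$, and $|S_1^\top v|\ge|v|/4$ for all $v$.

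Moving from $y$ to the origin in at most $1+|y|/\rho$ such branchings gives $N(y,v)\ge4^{-1-|y|/\rho}|v|$. Hence the excessive function $N(y+a,v)/c_0(a)$ dominates $|v|\one_\B(y)$, and \eqref{harnack} follows from minimality.

By \eqref{harnack}, the subspace $D=\{v:N(y,v)<\infty\}$ does not depend on $y$. Since $N$ is excessive, $S_j^\top D\subset D$. Now apply Lemma \ref{lem:inv}.
\end{proof}

\subsection{Infinite amplification: a continuum of solutions}

\begin{proposition}\label{prop:I}
If $N(y,v)=\infty$ for all $y$ and all $v\ne0$, then (I) holds.
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it a finite family of trees.}
Fix $y\in\overline\B$. Consider the set of all vectors $\sum_\ell S_\ell\zeta_\ell$, where the tree has root $y$ and $|\zeta_\ell|\le\one_\B(y_\ell)$. This set is convex, because two trees can be joined, with arbitrary weights, by a branching with equal children. Its support function is $N(y,\cdot)$. It is therefore all of $\R^n$.

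For $i=1,\dots,n$, choose a tree and vectors $\zeta_\ell$ that represent $4(n+1)\mathsf e_i$. Join these trees by a branching with $n+1$ equally likely children, all equal to $y$, the last of which is a leaf. Put $\Gamma_\ell=\frac14\zeta_\ell\mathsf e_i^\top$ on the $i$-th subtree and $\Gamma_\ell=0$ at the last leaf. Call $\ell$ \emph{active} if $\Gamma_\ell\neq0$. Then
\begin{equation}\label{gain}
\sum_\ell S_\ell\Gamma_\ell=I,\qquad|\Gamma_\ell p|\le\tfrac14|p|,\qquad y_\ell\in\B\ \text{ for every active }\ell .
\end{equation}
The inactive leaves have total probability at least $1/(n+1)$.

Small translations preserve these properties. By compactness, translates of finitely many trees provide such a tree for every root $y\in\overline\B$. After adding branchings with a single child, we may assume that all leaves of all these trees have the same depth $L$.

{\bf Step 2:} {\it solving across one tree.}
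Let $J=[s,t]\subset[0,T]$ and divide it into $L$ equal parts. Realize the successive branchings of the tree with root $y$ on these parts, using the rescaled increments of $W$. Let $\Omega_\ell$ be the event that leaf $\ell$ is reached. These events are independent of $\F_s$.

Let $p\in L^\infty(\F_s;\R^n)$ and $\beta\in M^\infty$ be small. Composing $L$ local solutions backward gives a solution $(\mathcal Y,\mathcal V)(p,\beta)$ of \eqref{local} on $J$ with terminal value
\begin{equation}\label{leafvalue}
\sum_\ell\one_{\Omega_\ell}(y_\ell+\Gamma_\ell p).
\end{equation}
By Lemma \ref{lem:local}, this map is defined on a ball around $(0,0)$, and it is bounded there together with its first two derivatives. The radius and the bounds do not depend on $y$ or $J$. Put $R(p,\beta)=\mathcal Y_s(p,\beta)-y$. Then $R(0,0)=0$. By Lemma \ref{lem:local}(iii), the derivative commutes with multiplication by bounded scalars that are known at the start of each part. The chain rule and \eqref{gain} therefore give $D_pR(0,0)=\mathrm{id}$.

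Hence there are $\varepsilon_0>0$ and $c_1\ge1$, depending only on $f$, such that on the set
\[
\mathcal U=\big\{(p,\beta):\|p\|_\infty\le2\varepsilon_0,\ \|\beta\|_{M^\infty}\le\varepsilon_0/(2c_1)\big\}
\]
we have $\|D_pR-\mathrm{id}\|\le\frac14$ and $\|D_\beta R\|\le c_1$. Given an $\F_s$-measurable $u$ with $|u|\le\varepsilon_0$, consider the map
\[
(p,\beta)\mapsto\Big(u+p-R(p,\beta),\ g\big(\cdot,\mathcal Y(p,\beta),\mathcal V(p,\beta)\big)\Big).
\]
On $\mathcal U$, its first component has norm at most $\varepsilon_0+\varepsilon_0/2+\varepsilon_0/2$. Its second component has $M^\infty$-norm and Lipschitz constant at most $c\kappa(|J|+|J|^{1/2})$. So there is $\delta\in(0,T)$ such that, for $|J|\le\delta$, the map sends $\mathcal U$ into itself and is a $\frac12$-contraction for the norm $\|p\|_\infty+4c_1\|\beta\|_{M^\infty}$.

The fixed point is a solution of the dynamics in \eqref{quad} on $J$, and it is bounded in $S^\infty\times\HB$ uniformly in $y$, $u$ and $J$. It starts at $y+u$ and ends at \eqref{leafvalue}. On $\Omega_\ell$ its final value is within $\varepsilon_0$ of $y_\ell$, and it \emph{equals} $y_\ell$ if $\ell$ is inactive.

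{\bf Step 3:} {\it concatenation.}
Let $t_k=\delta(1-2^{-k})$ and $\bar y_0=0$. On $[t_k,t_{k+1}]$ run the tree with root $\bar y_k$, and let $\bar y_{k+1}$ be the position of the leaf reached. If this leaf is active, then $\bar y_{k+1}\in\B$ and we continue. Otherwise we stop, and set $\tau=t_{k+1}$ and $\bar y=\bar y_{k+1}$. Each stage is the last with conditional probability at least $1/(n+1)$. Hence there are almost surely finitely many stages, and $\tau<\delta$.

Now fix $u\in\R^n$ with $|u|\le\varepsilon_0$ and put $Y_0=u$. Apply Step 2 at each stage, separately for each of the finitely many values of $\bar y_k$. The bound $|Y_{t_k}-\bar y_k|\le\varepsilon_0$ propagates, and $Y_\tau=\bar y$. After $\tau$, put $Z=0$ and let $dY_t=-g(t,Y_t,0)\,dt$. Then $Y$ is bounded. Also $Z\in\HB$, because the BMO norms on the stages are uniformly bounded and the number of remaining stages has a geometric tail. Neither $\tau$ nor $\bar y$ depends on $u$. Therefore $\xi:=Y_T$ does not depend on $u$.
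\end{proof}

\subsection{Finite amplification: failure of the a priori bound}

Throughout this subsection, $n\ge2$, $f$ is irreducible and $N$ is finite.

\begin{lemma}[Weighted maximum principle]\label{lem:MP}
There are $\vartheta\in\R^n$ and a norm $\|\cdot\|$ on $\R^n$ such that, for every branching and all vectors $\zeta_j$,
\begin{equation}\label{MP}
e^{-\vartheta\cdot y}\Big\|\sum_jS_j\zeta_j\Big\|\le\max_je^{-\vartheta\cdot y_j}\|\zeta_j\| .
\end{equation}
\end{lemma}

\begin{proof}
Put $m(F)=\sum_iF(0,\mathsf e_i)$. Let $\mathscr S$ be the set of finite excessive functions $F$ that are seminorms in $v$, satisfy \eqref{harnack} in place of $N$, and have $m(F)=1$. It contains $N/m(N)$, and it is convex and closed under pointwise limits. Its elements satisfy $F(y,v)\le|v|/c_0(-y)$. So $\mathscr S$ is compact in the product topology.

Let $T_aF=F(\cdot+a,\cdot)$. The maps $F\mapsto T_aF/m(T_aF)$ send $\mathscr S$ continuously into itself. By Zorn's lemma there is a minimal nonempty compact convex set $\mathscr S_0\subset\mathscr S$ that is invariant under all of them. For each $a$, the Schauder--Tychonoff theorem gives a number $\sigma(a)>0$ such that $\{F\in\mathscr S_0:T_aF=\sigma(a)F\}$ is nonempty. This set is compact and convex, and it is invariant because translations commute. Hence it equals $\mathscr S_0$.

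The function $\sigma$ is multiplicative, and $c_0(a)\le\sigma(a)\le1/c_0(-a)$. Thus $\sigma(a)=e^{\vartheta\cdot a}$ for some $\vartheta$. We obtain an excessive function $e^{\vartheta\cdot y}\mathfrak n(v)$, where $\mathfrak n$ is a nonzero seminorm. The kernel of $\mathfrak n$ is invariant under all $S_j^\top$, so $\mathfrak n$ is a norm by Lemma \ref{lem:inv}.

Let $\|\cdot\|$ be the dual norm, and let $M$ be the right side of \eqref{MP}. For every $v$,
\[
v\cdot\sum_jS_j\zeta_j\le\sum_j\mathfrak n(S_j^\top v)\|\zeta_j\|\le M\sum_je^{\vartheta\cdot y_j}\mathfrak n(S_j^\top v)\le Me^{\vartheta\cdot y}\mathfrak n(v).\qedhere
\]
\end{proof}

We also write $\|\cdot\|$ for the associated operator norm. A matrix $K$ is \emph{dissipative} if $\|e^{tK}\|\le1$ for all $t\ge0$. Dissipative matrices form a closed cone and have nonpositive trace. A vector $v$ \emph{supports} $u$ if $v\cdot u=\|u\|=1$ and $v\cdot u'\le\|u'\|$ for all $u'$. Every $u$ of norm one has such a vector.

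\begin{lemma}\label{lem:inf}
Let $z\in\R^{n\times d}$ and $x=z^\top\vartheta\in\R^d$.
\begin{enumerate}
\item[(i)] The matrix $K(z)=A_x(z)+\big(\frac12|x|^2-\vartheta\cdot f(z)\big)I$ is dissipative.
\item[(ii)] Suppose that $x=0$, that $\|u\cos s+w\sin s\|\le1$ for all $s\in\R$, and that $v$ supports $u$. Then $(v\cdot A_e(z)w)^2\le2\,\vartheta\cdot f(z)$ for every unit vector $e\in\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply \eqref{MP} to the branching $\xi=\varepsilon z\chi$, writing $\sum_jS_j\zeta_j=D\Phi(\xi)\zeta$.

(i) Take $\zeta=e^{\varepsilon x\cdot\chi}u$. The right side of \eqref{MP} is $\|u\|$. By \eqref{exp},
\[
e^{-\vartheta\cdot\Phi(\xi)}D\Phi(\xi)\zeta=u+\varepsilon^2K^\chi u+O(\varepsilon^3|u|),
\]
where
\[
K^\chi u=Df^\chi(z)(u\otimes x)+\big(\tfrac12\E(x\cdot\chi)^2-\vartheta\cdot f^\chi(z)\big)u .
\]
Thus $\|I+\varepsilon^2K^\chi\|\le1+O(\varepsilon^3)$. Since $e^{tK^\chi}=\lim_m(I+tK^\chi/m)^m$, the matrix $K^\chi$ is dissipative. So is its limit $K(z)$.

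(ii) Take $\zeta=u\cos(\varepsilon b\,e\cdot\chi)+w\sin(\varepsilon b\,e\cdot\chi)$ with $b\in\R$. As $\vartheta\cdot\xi=0$, \eqref{MP} gives $v\cdot D\Phi(\xi)\zeta\le e^{\vartheta\cdot\Phi(\xi)}$. By \eqref{exp} the terms of order $\varepsilon$ vanish, and those of order $\varepsilon^2$ yield
\[
b\,v\cdot Df^\chi(z)(w\otimes e)-\tfrac12b^2\,\E(e\cdot\chi)^2\le\vartheta\cdot f^\chi(z).
\]
Let $\chi\to W_1$ and maximize over $b$.
\end{proof}

\begin{lemma}\label{lem:alg}
There are $h\in\R^n$ and a unit vector $e\in\R^d$ with $\vartheta\cdot h=0$ and $\vartheta\cdot f(h\otimes e)>0$.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it $\vartheta\ne0$.}
Suppose that $\vartheta=0$. Rescale $\|\cdot\|$ so that its maximum on the Euclidean unit sphere is $1$, attained at $u$. A vector $v$ that supports $u$ satisfies $v\cdot u=1$ and $|v|\le1$, so $v=u$. Lemma \ref{lem:inf}(ii) applies to every Euclidean unit vector $w\perp u$ and gives $u\cdot A_e(z)w=0$. Hence $u^\perp$ is invariant, a contradiction.

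Let $E=\vartheta^\perp$, and fix $\hat u$ with $\vartheta\cdot\hat u=1$. By Lemma \ref{lem:inf}(i), the quadratic form $\vartheta\cdot f$ is nonnegative on $E^d$. Suppose that the lemma is false. Then this form vanishes on the rank-one matrices, which span $E^d$. Being nonnegative, it vanishes on all of $E^d$. We show that $E$ is then invariant, which is the desired contradiction.

{\bf Step 2:} {\it for $z\in E^d$, each $A_e(z)$ is a multiple of the identity.}
Let $|e|=1$, and put $\psi_e(z)=\vartheta\cdot A_e(z)\hat u$ and $M=A_e(z)-\psi_e(z)I$. By \eqref{sym},
\[
K(z+t\,\hat u\otimes e)=tM+O(t^2).
\]
Divide by $|t|$ and let $t\to0$ from either side. Both $M$ and $-M$ are dissipative, so $e^{tM}$ is a group of isometries. In particular, $M$ is diagonalizable over $\mathbb C$ with purely imaginary eigenvalues.

If $M\ne0$, there are $u,w\in\R^n$ and $\omega\ne0$ with $\|u\|=1$, $Mu=\omega w$ and $Mw=-\omega u$. The vectors $u\cos s+w\sin s=e^{sM/\omega}u$ all have norm one. A vector $v$ that supports $u$ must then satisfy $v\cdot w=0$, and so $v\cdot A_e(z)w=-\omega\ne0$. This contradicts Lemma \ref{lem:inf}(ii). Therefore $A_e(z)=\psi_e(z)I$. By linearity this holds for all $e\in\R^d$, and it shows that $\psi_e(z)$ does not depend on $\hat u$.

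{\bf Step 3:} {\it these multiples vanish.}
By Step 2 and \eqref{sym},
\begin{equation}\label{psi}
A_{e'}(w\otimes e)h=\psi_e(h\otimes e')\,w\qquad\text{for }h\in E,\ w\in\R^n .
\end{equation}
Taking $w=h$ and using Step 2 on the left shows that the bilinear form $(e,e')\mapsto\psi_e(h\otimes e')$ is symmetric.

Suppose that $\psi_e(h\otimes e)\ne0$ for some $h\in E$ and some unit vector $e$. We have
\[
\vartheta\cdot f((\hat u+th)\otimes e)=\vartheta\cdot f(\hat u\otimes e)+t\,\psi_e(h\otimes e),
\]
so $\hat u$ can be chosen with $\vartheta\cdot f(\hat u\otimes e)=0$. The matrix $\Lambda=A_e(\hat u\otimes e)$ then maps $\hat u$ to $2f(\hat u\otimes e)\in E$. By \eqref{psi} it maps $E$ into $\R\hat u$. Hence $\operatorname{tr}\Lambda=0$, and the dissipative matrix $K(\hat u\otimes e)=\Lambda+\frac12I$ has positive trace. This is impossible.

The symmetric form therefore vanishes. By \eqref{psi}, every $A_{e'}(z)$ with $z\in\R^{n\times d}$ annihilates $E$, so $E$ is invariant.
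\end{proof}

\begin{proposition}\label{prop:II}
Alternative (II) holds.
\end{proposition}

\begin{proof}
Take $h$ and $e$ from Lemma \ref{lem:alg}. Define $w\circ w'=A_e(w\otimes e)w'$. By \eqref{sym} this product is symmetric, and $w\circ w=2f(w\otimes e)$. A \emph{geodesic} is a solution of
\[
\ddot\gamma=-\dot\gamma\circ\dot\gamma .
\]
For a geodesic, write $a=\dot\gamma$ and $\varrho=-\vartheta\cdot a$, so that $\dot\varrho=\vartheta\cdot(a\circ a)$. The derivative $X(t)$ of $a(t)$ with respect to $a(0)$ solves $\dot X=-2A_e(a\otimes e)X$ with $X(0)=I$.

{\bf Step 1:} {\it geodesics with $\varrho(0)>0$.}
We have $K(a\otimes e)=-\varrho A_e(a\otimes e)+\frac12(\varrho^2-\dot\varrho)I$. As long as $\varrho>0$, this gives
\[
\dot X=\Big(\frac2\varrho K(a\otimes e)-\Big(\varrho-\frac{\dot\varrho}\varrho\Big)I\Big)X .
\]
Since $K(a\otimes e)$ is dissipative,
\[
\|X(t)\|\le\frac{\varrho(t)}{\varrho(0)}\exp\Big(-\int_0^t\varrho\,ds\Big).
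\]
As $X(t)$ is invertible, $\varrho$ cannot reach $0$ within the forward interval of existence. Integrating, we find on that interval
\begin{equation}\label{int}
\int_0^t\|X(s)\|\,ds\le\frac1{\varrho(0)} .
\end{equation}
This bound has three consequences.

First, $\dot a$ solves the same linear equation as $X$, so $\dot a=X\dot a(0)$. By \eqref{int}, $a$ is bounded, and the geodesic exists for all $t\ge0$.

Second, $\frac d{dt}(ta)=a+t\dot a$ also solves that equation, so it equals $Xa(0)$. By \eqref{int}, $ta(t)$ converges to some $w$ as $t\to\infty$. From $|\dot a|\le c|a|^2$ we get $1/|a(t)|\le1/|a(0)|+ct$, and hence $w\ne0$. Thus $\gamma(t)/\log t\to w$, and $|\gamma(t)|\to\infty$.

Third, the derivative of $\gamma(t)$ with respect to $a(0)$ is $\int_0^tX\,ds$. Integrate \eqref{int} along a segment of initial velocities in the half-space $\{\vartheta\cdot a<0\}$. It follows that any two geodesics with $\varrho(0)>0$ stay at a bounded distance from each other for $t\ge0$.

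{\bf Step 2:} {\it a geodesic whose two ends stay together.}
Let $\gamma(0)=0$ and $\dot\gamma(0)=h$. Both $t\mapsto\gamma(t)$ and $t\mapsto\gamma(-t)$ are geodesics, and both have $\varrho(0)=0$ and $\dot\varrho(0)=2\,\vartheta\cdot f(h\otimes e)>0$. So both have $\varrho(t_0)>0$ for some small $t_0>0$, and Step 1 applies from time $t_0$. Hence $\gamma$ is defined on $\R$, and
\[
\sup_{t\ge0}|\gamma(t)-\gamma(-t)|<\infty,\qquad\lim_{t\to\infty}|\gamma(t)|=\infty .
\]

{\bf Step 3:} {\it the solutions.}
Take $T=\infty$, and let $\tau_m$ be the exit time of $e\cdot W$ from $(-m,m)$. Put
\[
Y^m_t=\gamma(e\cdot W_{t\wedge\tau_m})-\gamma(m),\qquad Z^m_t=\one_{\{t<\tau_m\}}\,\dot\gamma(e\cdot W_t)\otimes e .
\]
Both processes are bounded, and $Z^m\in\HB$ because $\E_t(\tau_m-t)^+\le m^2$. By It\^o's formula they solve \eqref{quad} with $g=0$. The terminal value is $0$ or $\gamma(-m)-\gamma(m)$, which is bounded uniformly in $m$. Finally, $|Y_0^m|=|\gamma(m)|\to\infty$.
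\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:harnack}, either Proposition \ref{prop:I} or Proposition \ref{prop:II} applies. The a priori bound excludes (II).

It remains to show that the system with $g=0$ is not well posed. Take $T=\infty$ and suppose that every $\xi$ has at most one solution. Then (I) fails, so (II) holds. Let $\xi^m$ be the terminal values in (II), realized with the Brownian motion $W'=W_{1+\cdot}-W_1$. Let $(\Omega_m)\subset\F_1$ be a partition into sets of positive probability. The random vector $\xi=\sum_m\one_{\Omega_m}\xi^m$ is bounded.

Suppose that $(Y,Z)$ is a solution for $\xi$. Fix a path of $W$ on $[0,1]$ that lies in $\Omega_m$. By Fubini's theorem, for almost every such path $(Y_{1+\cdot},Z_{1+\cdot})$ is a solution in the filtration of $W'$ with terminal value $\xi^m$. (The BMO bound only needs to be checked at rational times.) Uniqueness gives $Y_1=Y_0^m$ on $\Omega_m$. Then $Y$ is unbounded, a contradiction. So $\xi$ has no solution.
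\end{proof}

\section{Consequences for regime switching and equilibria}\label{sec:app}

\subsection{Two equations, and regime switching on an infinite horizon}

For $n=2$, a driver that is not irreducible is triangular. Theorem \ref{thm:main} and Corollary \ref{cor:bmo} thus give a complete criterion.

\begin{corollary}
Let $n=2$ and $g=0$, and let $f$ satisfy the a priori bound. Then every bounded $\xi$ has at most one solution if and only if $f$ is triangular.
\end{corollary}

The family in \cite{Wang} is $f^i(z)=z^i(z^1+z^2)-\frac{\alpha_i}2(z^i)^2$. For it, $A(\mathsf e_1)$ and $A(\mathsf e_2)$ share an eigenvector exactly when $(\alpha_1-1)(\alpha_2-1)=1$, which is the critical curve found there.

The next corollary is in the infinite-horizon format of \cite{CFX}. It shows that discounting, regime switching and transversality conditions do not select a solution.

\begin{corollary}
Let $n\ge2$, and let $f$ be irreducible and satisfy the a priori bound. Let $(q^{ij})$ be a generator matrix, and let $r^1,\dots,r^n$ be bounded progressively measurable discount rates. Then there is a bounded progressively measurable process $b$, vanishing on $[2,\infty)$, such that
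\[
-dY^i_t=\Big[f^i(Z_t)-r^i_tY^i_t+\sum_{j=1}^nq^{ij}Y^j_t+b^i_t\Big]dt-Z^i_t\,dW_t,\qquad i=1,\dots,n,\quad t\ge0,
\]
has solutions that vanish on $[2,\infty)$ and whose initial values fill a ball.
\end{corollary}

\begin{proof}
Apply (I) with $T=1$ and $g^i(t,y)=-r^i_ty^i+\sum_jq^{ij}y^j$. Extend every solution by $Y_t=(2-t)^+\xi$ and $Z_t=0$ for $t\ge1$. Take $b_t=\one_{[1,2)}(t)\big(\xi-g(t,(2-t)\xi)\big)$.
\end{proof}

\subsection{Nash and Radner equilibria}

We use two standard facts \cite{Ka}. The stochastic exponential $\mathcal E$ of a continuous BMO martingale is a uniformly integrable martingale. The associated change of measure preserves $\HB$.

In the first model $d=1$, and $n$ traders choose trading rates $a^i\in\HB$. The price $W$ acquires the drift $\sum_ja^j$. That is, the reference measure is replaced by $\mathbb P^a$, with density $\mathcal E(\int\sum_ja^j\,dW)_T$. Trader $i$ holds a claim $\xi^i$ on the price path and maximizes $\E^a[\xi^i-\frac12\int_0^T(a^i_t)^2dt]$.

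In the second model $d=2$, and one asset is traded, with $dP=\lambda\,dt+dW^1$. Agent $i$ has risk tolerance $\delta_i>0$ and endowment $H^i$. The agent chooses $\pi^i\in\HB$ to maximize the certainty equivalent
\[
-\delta_i\log\E\exp\Big(-\frac1{\delta_i}\Big(H^i+\int_0^T\pi^i\,dP\Big)\Big).
\]
A process $\lambda\in\HB$ is a \emph{Radner equilibrium} if there are optimal strategies with $\sum_i\pi^i=0$.

\begin{theorem}
Let $n\ge2$ and $T\in(0,\infty]$.
\begin{enumerate}
\item[(i)] There are bounded claims for which the set of Nash equilibrium payoff vectors has nonempty interior in $\R^n$.
\item[(ii)] For any risk tolerances, there are bounded endowments for which the set of vectors of certainty equivalents attained in Radner equilibria has nonempty interior in $\R^n$.
\end{enumerate}
In both cases there is a continuum of equilibria, and some are strictly better for every agent than others.
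\end{theorem}

\begin{proof}
By Lemma \ref{lem:models}, (I) holds for both model drivers. It suffices to turn each solution into an equilibrium.

(i) Let $(Y,Z)$ solve the system with driver \eqref{game}. Suppose that $a^j=Z^j$ for $j\ne i$. Under $\mathbb P^a$, the process $Y^i-\frac12\int(a^i)^2dt$ is the sum of a uniformly integrable martingale and $-\frac12\int(a^i-Z^i)^2dt$. So trader $i$ obtains at most $Y^i_0$, with equality for $a^i=Z^i$. Hence $Z$ is a Nash equilibrium with payoff vector $Y_0$.

(ii) Let $\alpha_i=\delta_i/\sum_j\delta_j$ and $H^i=\delta_i\xi^i$. Let $(Y,Z)$ solve the system with driver \eqref{radner}, and write $Z=(\mu,\nu)$ and $\lambda=\alpha\cdot\mu$. For a strategy $\pi^i$ put $\theta=\pi^i/\delta_i$. It\^o's formula gives
\begin{equation}\label{ver}
e^{-Y^i-\int\theta\,dP}=e^{-Y_0^i}\,\mathcal E\Big(-\int(\theta+\mu^i)\,dW^1-\int\nu^i\,dW^2\Big)\exp\Big(\frac12\int(\theta+\mu^i-\lambda)^2dt\Big).
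\end{equation}
So $\pi^i=\delta_i(\lambda-\mu^i)$ is optimal, with certainty equivalent $\delta_iY_0^i$. These strategies sum to zero. Since $\lambda$ determines the optimal values, different $Y_0$ give different equilibria.
\end{proof}

\section{Conclusion}

For linear systems whose BMO coefficient ranges over a space of matrices, triangularity is the exact condition for well-posedness. For a fixed quadratic driver with at least two equations, well-posedness for all bounded data requires a subsystem that decouples. Without one, the a priori bound that underlies existence proofs forces non-uniqueness.

The condition in the quadratic case is necessary but not sufficient, since the non-existence example of \cite{FdR} is triangular. We have not classified the reducible drivers with $n\ge3$ for which bounded solutions are unique. The terminal values that we construct depend on the whole path, so there is no conflict with uniqueness for regular Markovian data.

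\begin{appendix}
\section{Proof of Lemma \ref{lem:models}}\label{app}

For \eqref{game}, differentiation gives $(A(\mathsf e_j)-I)w=\big(\sum_{l\ne j}w^l\big)\mathsf e_j$. If $w\ne0$, the $n$ sums $\sum_{l\ne j}w^l$ do not all vanish. So a nonzero invariant subspace contains some $\mathsf e_j$. It then contains $\mathsf e_i=(A(\mathsf e_i)-I)\mathsf e_j$ for every $i\ne j$, and is all of $\R^n$. For any solution, $Y^i$ is a bounded martingale under the measure with density $\mathcal E\big(\int(\sum_jZ^j-\frac12Z^i)\,dW\big)_T$. Hence $|Y_0^i|\le\|\xi^i\|_\infty$.

For \eqref{radner}, we have $A_2(z)=-\operatorname{diag}(\nu)$, so every invariant subspace is spanned by standard basis vectors. Moreover,
\[
(A_1(z)w)^i=-\lambda w^i-(\alpha\cdot w)(\mu^i-\lambda).
\]
For $w=\mathsf e_j$ and $\mu=\mathsf e_i$ with $i\ne j$, this equals $-\alpha_j(1-\alpha_i)\ne0$. So an invariant subspace that contains one basis vector contains them all.

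Finally, \eqref{ver} with $\theta=0$ shows that $e^{-Y^i}$ is a submartingale, which gives $Y^i_0\ge-\|\xi^i\|_\infty$. The process $\alpha\cdot Y$ has drift $\frac12\lambda^2+\frac12\sum_i\alpha_i(\nu^i)^2\ge0$, which gives $\alpha\cdot Y_0\le\|\xi\|_\infty$. Together these inequalities bound $Y_0$. \qed
\end{appendix}

\end{document}
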